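\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\len}{\operatorname{length}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}

\title[Newton slopes and non-degeneracy]
{Newton slopes and non-degenerate sections of abelian schemes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A section of an abelian scheme is non-degenerate if its N\'eron--Tate class is big.
Over $\mathbb{C}$, the numerical dimension of this class is read off from the Betti map.
Over $\Fp$, we compare it with the largest codimension of a component of a torsion locus.
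The two numbers always agree within a factor two. They are equal if the Newton polygon is at
distance at most $1/2$ from the supersingular one. For such families, in every dimension,
a non-degenerate variety over the function field of a curve has dense small points only if it has
dense torsion points. Equality for the remaining Newton polygons is left open.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and varieties and curves
are integral. Let $S$ be a smooth affine variety of dimension $n\ge1$ over $k$. Let $A\to S$ be an
abelian scheme of relative dimension $g\ge 1$, let $L$ be a symmetric, rigidified, relatively ample
line bundle on $A$, and let $P\in A(S)$. We assume that all fibres of $A$ have the same Newton
polygon, which is true after shrinking $S$. A subvariety $X$ of an abelian scheme fits into this
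setting: take for $S$ an open subset of $X$ and for $P$ the tautological section.

Tate's limit process turns $P^*L$ into a nef class, the pull-back of the invariant adelic line
bundle of Yuan and Zhang \cite{YZ}. We write $\nu(P)$ for its numerical dimension. An elementary
definition is given in section \ref{degrees}.\\

Non-degeneracy: {\it The section $P$ is non-degenerate if $\nu(P)=n$.}\\

In characteristic zero, $P$ is non-degenerate exactly when its Betti map has real rank $2n$
somewhere. This rank was studied by Andr\'e, Corvaja and Zannier \cite{ACZ} and determined by Gao
\cite{Gao}. The criterion is behind the height inequality of Dimitrov, Gao and Habegger \cite{DGH}
and the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}. The analogue of the latter
for points of small height is the relative Bogomolov conjecture (\cite{Zh}, \cite{DGH2}), which
K\"uhne \cite{Ku} proved for products of elliptic curves.

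In characteristic $p$ there is no Betti map. Xie and Yuan \cite{XY} prove the geometric Bogomolov
conjecture by reducing it to a statement on torsion points. Yuan \cite{Yu} obtains bigness for
families of curves from the admissible canonical bundle. For uniform height gaps, see also Lin, Lu
and Yap \cite{LLY}. We know of no earlier replacement for the rank criterion that applies to a
section of a simple abelian scheme with a generically finite moduli map, over a base of arbitrary
dimension.

There is a natural candidate. Call {\em torsion leaf} an irreducible component of one of the closed sets
$$\{t\in S\ :\ NP(t)=0\},\qquad N\ge1 .$$
Let $\beta(P)$ be the largest codimension of a torsion leaf, and put $\beta(P)=0$ if there is none.
The zero section is locally defined by $g$ equations, so $\beta(P)\le\min(n,g)$. Over $\mathbb{C}$,
torsion leaves are components of fibres of the Betti map. Over $\Fp$, every closed point of $S$
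lies on a torsion leaf. So $\beta(P)$ takes the place of half the Betti rank.\\

Rank problem: {\it Let $k=\Fp$. Is $\nu(P)=\beta(P)$?}\\

We solve this problem for some Newton polygons in every dimension, and up to a factor two for all
the others. We do not solve it in general. In particular the ordinary case remains open.

The formal group of a geometric fibre of $A$ is isogenous to a product of isoclinic groups, of
dimensions $d_j$ and heights $h_j$. List each ratio $h_j/d_j$ exactly $d_j$ times. This gives the
{\em weights}
$$1\le w_1\le\dots\le w_g .$$
Their sum is $2g-f$, where $f$ is the $p$-rank. The {\em defect} of $A$ is the integer
$$\delta=\sum_{i=1}^g\max(0,2-w_i)=\sum_j\max(0,2d_j-h_j).$$
It is twice the largest vertical distance between the Newton polygon of $A$ and the supersingular
one. Thus $\delta=0$ for supersingular fibres and $\delta=g$ for ordinary ones.

\begin{thm}\label{uno}
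Write $\beta=\beta(P)$. Then
$$2\nu(P)\ge w_1+\dots+w_\beta .$$
If $k=\Fp$, then moreover
$$\max\Bigl(\frac{\beta}{2},\ \beta-\frac{\delta}{2}\Bigr)\le\nu(P)\le\beta .$$
\end{thm}

Since $\nu(P)$ is an integer, the two bounds meet when the defect is small. For bigness alone, the
following condition suffices:
\begin{equation}\tag{N}\label{N}
n>g\qquad\text{or}\qquad w_1+\dots+w_n>2n-2 .
\end{equation}
It holds for every $n$ if $\delta\le1$. It also holds for $n=g$ whenever $f\le1$.

For a curve $\Gamma\subset S$, let $\hat h(\Gamma)$ be the N\'eron--Tate height of $P$ over
$k(\Gamma)$. Let $\deg\Gamma$ be the degree of $\Gamma$ in a fixed affine embedding of $S$.

\begin{thm}\label{due}
Let $k=\Fp$. If $\delta\le1$, then $\nu(P)=\beta(P)$. Under the weaker condition \eqref{N}, the
following are equivalent:
\begin{enumerate}
\item[(i)] $P$ is non-degenerate;
\item[(ii)] for some $N\ge1$, the section $NP$ has an isolated zero;
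\item[(iii)] there are $\epsilon>0$ and a dense open $U\subset S$ such that
$\hat h(\Gamma)\ge\epsilon\deg\Gamma$ for every curve $\Gamma$ meeting $U$.
\end{enumerate}
\end{thm}

So one isolated zero, which can be checked at a single point over a finite field, bounds the height
from below on every curve through a dense open set.

Defect one means that the slopes different from $1/2$ are $m/(2m+1)$ and $(m+1)/(2m+1)$, each with
multiplicity $2m+1$, for some $0\le m\le (g-1)/2$. These families need not be isotrivial or split.
The corresponding strata of the moduli space have dimension greater than $\lfloor g^2/4\rfloor$
\cite{Oo} and full symplectic monodromy \cite{Ch}, \cite{CO}. Hence their geometric generic fibres
have endomorphism ring $\mathbb{Z}$.

We now turn to small points. Let $B$ be a smooth projective curve over $\Fp$, with function field
$K$. Let $S\to B$ be a dominant morphism whose generic fibre $X$ is geometrically integral, of
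dimension $d=n-1\ge1$. A closed point $x\in X$ is the generic point of a curve $\Gamma\subset S$,
and we set $\hat h(x)=\hat h(\Gamma)/[K(x):K]$.

\begin{cor}\label{tre}
Assume \eqref{N}, for instance $\delta\le1$. Suppose that the restriction of $P$ to the
$K$-variety $X$ is non-degenerate. If the set $\{x:\hat h(x)\le\theta\}$ is dense in $X$ for every
$\theta>0$, then the points $x$ at which $P(x)$ is torsion are dense in $X$.
\end{cor}

For these varieties, the relative Bogomolov and relative Manin--Mumford statements are therefore
equivalent.

To prove theorem \ref{uno} we follow the sections $p^sNP$ near one torsion leaf, of codimension
$c$. Their degrees are $O(p^{2s\nu(P)})$. On the formal group, multiplication by $p$ is
inseparable, and the slope filtration of Oort and Zink \cite{OZ} measures by how much. This gives a
multiplicity along the leaf of order at least $p^{s(w_1+\dots+w_c)}$. B\'ezout's inequality
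compares the two.

Some ingredients are borrowed. Bounding a degree from below by intersecting with torsion, and then
applying Siu's criterion to get a height inequality, is Habegger's method \cite{Ha}; see also
\cite{DGH}. There one counts many torsion points, while here a single leaf is counted with a large
multiplicity. For $g=1$, the growth of that multiplicity is classical.

Section \ref{prel} contains the definitions and the estimate for the degrees. Section \ref{upper}
proves $\nu(P)\le\beta(P)$, and section \ref{local} is the local study. The proofs are completed in
section \ref{concl}, using two lemmas on lengths which are postponed to section \ref{lengths}. The
appendix discusses what is missing for other Newton polygons.

\section{Preliminaries}\label{prel}

\subsection{Models}
Fix a closed embedding of $S$ in an affine space, and let $\overline S$ be its projective closure.
The hyperplane at infinity gives a very ample effective Cartier divisor $D$ with support
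$\overline S\setminus S$.

A {\em model} is a projective variety with a birational morphism to $\overline S$ which is an
isomorphism over $S$. We identify a Cartier divisor on a model with its pull-backs to higher
models. Finitely many divisors always live on a common model, and their intersection numbers do not
depend on its choice. A subvariety of $S$ is identified with its closure in the model at hand. In
particular $\deg\Gamma=D\cdot\Gamma$.

For $\QQ$-Cartier classes, write $E\preceq E'$ if $E'-E$ is $\QQ$-linearly equivalent, on some
model, to an effective $\QQ$-Cartier divisor whose support does not meet $S$. In this case
\begin{equation}\label{curve}
E\cdot\Gamma\le E'\cdot\Gamma\qquad\text{for every curve }\Gamma\subset S .
\end{equation}
If in addition $E,E',H_1,\dots,H_{n-i}$ are nef, then replacing one factor at a time gives
\begin{equation}\label{mono}
E^i\cdot H_1\cdots H_{n-i}\le E'^{\,i}\cdot H_1\cdots H_{n-i}.
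\end{equation}

We shall use Siu's criterion \cite[Theorem 2.2.15]{La}, which is valid in every characteristic. Let
$E$ and $E'$ be nef $\QQ$-divisors on a projective variety of dimension $i\ge1$. If
$E^i>i\,E^{i-1}\cdot E'$, then some positive multiple of $E-E'$ has a non-zero section.

\subsection{Degrees of the multiples of a section}\label{degrees}
After replacing $L$ by a power, we may assume that $A$ is closed in $\PP^b\times S$ and that
$L=\OO(1)$. A section $Q\in A(S)$ gives a morphism $S\to\PP^b$, which extends to some model. Let
$L_Q$ be the pull-back of $\OO(1)$ to that model. It is nef.

\begin{lem}\label{tate}
For every $N\ge1$ there is an integer $C_N>0$ such that, for all $Q\in A(S)$,
$$N^2L_Q-C_ND\preceq L_{NQ}\preceq N^2L_Q+C_ND .$$
\end{lem}

\begin{proof}
Embed $A$ in $\PP^b\times\PP^b\times S$ as the graph of $[N]$. Let $A'$ be the normalization of its
closure in $\PP^b\times\PP^b\times\overline S$. Since $A$ is smooth over $k$ and proper over $S$,
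the part of $A'$ over $S$ is $A$.

As $L$ is symmetric and rigidified, $[N]^*L\cong L^{N^2}$. So the bundle $\OO(-N^2,1)$ on $A'$ is
trivial on $A$, and it comes from a Cartier divisor $E$ supported over $D$. Because $A'$ is normal,
both $C_ND+E$ and $C_ND-E$ are effective for $C_N$ large. Pull these two divisors back to a model
on which $Q$ extends to a morphism to $A'$.
\end{proof}

Put
$$\ell_s=p^{-2s}L_{p^sP},\qquad \epsilon_s=C_p\,p^{-2s},\qquad a_i(s)=\ell_s^{\,i}\cdot D^{n-i}.$$
Apply lemma \ref{tate} with $N=p$ and sum a geometric series. For $r\ge s$ we get
\begin{equation}\label{cauchy}
\ell_r\preceq\ell_s+\epsilon_sD,\qquad \ell_s\preceq\ell_r+\epsilon_sD .
\end{equation}
By \eqref{mono},
\begin{equation}\label{both}
a_i(r)\le\sum_{j\le i}\binom ij\epsilon_s^{\,i-j}a_j(s),\qquad
a_i(s)\le\sum_{j\le i}\binom ij\epsilon_s^{\,i-j}a_j(r).
\end{equation}
The first inequality, with $s=0$, shows that the numbers $a_i(r)$ are bounded. The two together
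then give $a_i(r)-a_i(s)=O(\epsilon_s)$. Hence the limits $a_i=\lim_s a_i(s)$ exist. They are
non-negative, and $a_0>0$.

\begin{defi}
We set $\nu(P)=\max\{i:a_i>0\}$.
\end{defi}

\begin{lem}\label{growth}
Fix integers $N\ge1$, $m\ge0$ and $0\le c\le n$. As $s\to\infty$,
$$(L_{p^sNP}+mD)^c\cdot D^{n-c}=O\bigl(p^{2s\nu(P)}\bigr).$$
\end{lem}

\begin{proof}
Let $r\to\infty$ in the second inequality of \eqref{both}, and multiply by $p^{2si}$. Since $a_j=0$
for $j>\nu(P)$,
$$L_{p^sP}^{\,i}\cdot D^{n-i}\le\sum_{j\le i}\binom ij C_p^{\,i-j}p^{2sj}a_j=O\bigl(p^{2s\nu(P)}\bigr).$$
By lemma \ref{tate}, $L_{p^sNP}+mD\preceq N^2L_{p^sP}+(m+C_N)D$. Apply \eqref{mono} and expand.
\end{proof}

\subsection{Heights of curves}
Let $\Gamma\subset S$ be a curve. The number $L_Q\cdot\Gamma$ is the Weil height of $Q$ over
$k(\Gamma)$, so $\hat h(\Gamma)=\lim_s\ell_s\cdot\Gamma$. This limit is zero if $P$ is torsion on
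$\Gamma$. From \eqref{curve} and \eqref{cauchy} we obtain, for every $s$,
\begin{equation}\label{height}
\hat h(\Gamma)\ge(\ell_s-2\epsilon_sD)\cdot\Gamma+\epsilon_s\deg\Gamma .
\end{equation}

\section{The upper bound}\label{upper}

If $a_i>0$, then a general linear section of dimension $i$ contains few curves of small height.
Over $\Fp$ this produces a torsion leaf of codimension at least $i$.

\begin{propo}\label{slice}
Let $1\le i\le n$ and suppose $a_i>0$. There are a subvariety $T\subset S$ of dimension $i$, cut
out by $n-i$ hyperplanes, a dense open $U\subset T$ and $\epsilon>0$, such that
$$\hat h(\Gamma)\ge\epsilon\deg\Gamma$$
for every curve $\Gamma\subset T$ meeting $U$.
\end{propo}

\begin{proof}
Since $\epsilon_s\to0$, we can fix $s$ with $a_i(s)>2i\,\epsilon_s\,a_{i-1}(s)$. Take a model $S'$
carrying $\ell_s$, and cut it by $n-i$ general hyperplanes. The linear system has no base points.
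So the intersection has pure dimension $i$, and none of its components lies in $S'\setminus S$. By
Bertini's theorems \cite{Jo}, its trace $T$ on $S$ is smooth and irreducible. Hence the closure
$T'$ of $T$ in $S'$ represents $D^{n-i}$.

By the choice of $s$, Siu's criterion applies on $T'$ to $\ell_s$ and $2\epsilon_sD$. So a positive
multiple of $\ell_s-2\epsilon_sD$ has a non-zero section on $T'$. Let $U\subset T$ be the set where
this section does not vanish. A curve $\Gamma\subset T$ meeting $U$ satisfies
$(\ell_s-2\epsilon_sD)\cdot\Gamma\ge0$. Now \eqref{height} gives the claim with
$\epsilon=\epsilon_s$.
\end{proof}

\begin{cor}\label{leq}
If $k=\Fp$, then $\nu(P)\le\beta(P)$.
\end{cor}

\begin{proof}
We may assume $i=\nu(P)\ge1$. Take $T$ and $U$ as above, and a closed point $t\in U$. The point
$P(t)$ is defined over a finite field, so $NP(t)=0$ for some $N\ge1$. Let $Z$ be a component
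through $t$ of the zero locus of $NP$.

A curve in $Z\cap T$ through $t$ would have height zero, which proposition \ref{slice} excludes. So
$t$ is isolated in $Z\cap T$. As $T$ is defined by $n-i$ equations, $\dim Z\le n-i$.
\end{proof}

\section{Multiplication by $p$ along a torsion leaf}\label{local}

We first recall the theorem of Oort and Zink \cite[Theorem 2.1]{OZ}. The letter $F$ denotes the
relative Frobenius.

\begin{thm}[Oort--Zink]\label{oz}
Over an integral, normal, noetherian scheme of characteristic $p$, every $p$-divisible group with
constant Newton polygon is isogenous to a completely slope divisible group $Y$. This means that
there are integers $e\ge1$ and $e\ge r_1>\dots>r_m\ge0$, and a filtration
$$0=Y_0\subset Y_1\subset\dots\subset Y_m=Y$$
by $p$-divisible subgroups, with the following property. For each $i$, the quasi-isogeny
$p^{-r_i}F^e:Y_i\to Y_i^{(p^e)}$ is an isogeny, and it induces an isomorphism
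$Y_i/Y_{i-1}\to(Y_i/Y_{i-1})^{(p^e)}$.
\end{thm}

We may assume that the quotients $Y_i/Y_{i-1}$ are non-zero. The ratio of dimension to height of
$Y_i/Y_{i-1}$ is then $r_i/e$.

Let $Q\in A(S)$, and let $Z$ be an irreducible component of its zero locus, of codimension $c\ge1$.
Let $(R,\mm)$ be the completion of the local ring $\OO_{S,Z}$. It is regular of dimension $c$. Let
$I_s\subset R$ be the ideal of the zero scheme of $p^sQ$. By the choice of $Z$, the ideal $I_0$ is
$\mm$-primary.

\begin{propo}\label{slopes}
Every $I_s$ is $\mm$-primary. Moreover there is $\kappa>0$ with the following property. For all
large $s$ there are $f_1,\dots,f_g\in R$ such that
$$I_s\subset(f_1,\dots,f_g),\qquad f_j\in\mm^{q_j},\qquad q_j=\lceil\kappa\,p^{sw_j}\rceil .$$
\end{propo}

\begin{proof}
Let $G$ be the connected part of $A[p^\infty]$ over $R$. Its Newton polygon is constant, because
that of $A$ is constant and the quotient $A[p^\infty]/G$ is \'etale. In particular all fibres of
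$G$ are connected.

Connected $p$-divisible groups over $R$ are the same as divisible formal Lie groups, and $G$
corresponds to the formal group of $A$ \cite[\S 2]{Ta}. By a point of such a group we mean a point
with coordinates in $\mm$. Thus $Q$ is a point of $G$, and $I_s$ is generated by the coordinates of
$p^sQ$.

Let $\qq$ be a prime ideal containing $I_s$. Modulo $\qq$, the section $Q$ factors through
$G[p^s]$. The fibre of $G[p^s]$ at $\qq$ is infinitesimal, so $Q$ vanishes at $\qq$. Hence
$\qq\supset I_0$, and $\qq=\mm$. This proves the first claim.

For the second claim, apply theorem \ref{oz} to the Serre dual $G^t$, and put $G_i=Y_i^t$. We
obtain epimorphisms of $p$-divisible groups
$$G_m\to G_{m-1}\to\dots\to G_1\to G_0=0,$$
where $G_m$ is isogenous to $G$. The kernel of $G_i\to G_{i-1}$ is the isoclinic group
$(Y_i/Y_{i-1})^t$. Its ratio of height to dimension is $e/b_i$, where $b_i=e-r_i$. All these groups
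are connected, so $b_i\ge1$. The weights of $A$ are the numbers $e/b_i$, each repeated
$\dim G_i-\dim G_{i-1}$ times.

On $Y_i$ we have $F^e=p^{r_i}\Phi_i$ for an isogeny $\Phi_i$. Dually, the Verschiebung of $G_i$
satisfies $V^e=p^{r_i}\Phi_i^t$. Now $V^eF^e=p^e$, and groups of homomorphisms between
$p$-divisible groups have no torsion. Therefore
$$p^{b_i}=\Phi_i^t\circ F^e\qquad\text{on }G_i .$$

The map $F^e$ raises coordinates to the power $p^e$. Any homomorphism is given by power series
without constant term. So, if a point $y$ of $G_i$ has coordinates in $\mm^a$, then $py$ has
coordinates in $\mm^a$, and $p^{b_i}y$ has coordinates in $\mm^{ap^e}$. By induction, for every
point $y$ of $G_i$ and every $u\ge0$, the coordinates of $p^uy$ have $\mm$-adic order at least
\begin{equation}\label{order}
p^{e\lfloor u/b_i\rfloor}\ge p^{-e}\,p^{ue/b_i}.
\end{equation}

Dimensions are additive in exact sequences of $p$-divisible groups. So $G_i\to G_{i-1}$ is
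surjective on the tangent spaces of the closed fibres, and coordinates on $G_{i-1}$ can be
completed to coordinates on $G_i$. Give the weight $e/b_i$ to the coordinates added at step $i$. We
obtain coordinates $x_1,\dots,x_g$ on $G_m$, which we number so that $x_j$ has weight $w_j$. A
coordinate added at step $i$ factors through $G_i$. Hence, by \eqref{order}, for every point $y$ of
$G_m$ the element $x_j(p^uy)$ has order at least $p^{-e}p^{uw_j}$.

Finally choose isogenies $\psi:G\to G_m$ and $\psi':G_m\to G$ with $\psi'\psi=p^{s_0}$. For
$s\ge s_0$ put
$$f_j=x_j\bigl(p^{s-s_0}\psi(Q)\bigr).$$
Since $p^sQ=\psi'(p^{s-s_0}\psi(Q))$, the coordinates of $p^sQ$ lie in $(f_1,\dots,f_g)$. The
orders of the $f_j$ are as required, with $\kappa=p^{-e-s_0w_g}$.
\end{proof}

\section{The proofs of the theorems: conclusion}\label{concl}

\begin{proof}[Proof of theorem \ref{uno}]
We start with the first inequality. It is empty if $\beta=0$. Otherwise choose $N\ge1$ and a
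component $Z$ of the zero locus of $Q=NP$, of codimension $c=\beta$.

Since $L$ is rigidified, the zero section of $A\subset\PP^b\times S$ has the form
$(z_0:\dots:z_b)$, where the $z_i\in\OO(S)$ generate the unit ideal. It is defined, as a scheme, by
the linear forms $z_iX_j-z_jX_i$. Choose $m$ such that all the $z_i$ are sections of $\OO(mD)$, and
put
$$H_s=L_{p^sQ}+mD .$$
Pulling back the linear forms by $p^sQ$, we get global sections of the nef divisor $H_s$ which
generate $I_s$.

By proposition \ref{slopes}, $I_s$ is $\mm$-primary. As $k$ is infinite, there are $c$ linear
combinations $\sigma_1,\dots,\sigma_c$ of these sections which still generate an $\mm$-primary
ideal. Its colength is the same in $\OO_{S,Z}$ and in $R$. For $s$ large we have
$$\kappa^c\,p^{s(w_1+\dots+w_c)}\le\len R/(\sigma_1,\dots,\sigma_c)\le H_s^c\cdot D^{n-c}
=O\bigl(p^{2s\nu(P)}\bigr).$$
The first step is proposition \ref{slopes} with lemma \ref{low}. The second is lemma \ref{bezout},
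and the third is lemma \ref{growth}. Letting $s\to\infty$ gives
$w_1+\dots+w_c\le2\nu(P)$.

Each weight is at least $1$, so $w_1+\dots+w_\beta\ge\beta$. Also
$$2\beta-(w_1+\dots+w_\beta)=\sum_{i\le\beta}(2-w_i)\le\delta .$$
These two remarks give the lower bounds in the second statement. The upper bound is corollary
\ref{leq}.
\end{proof}

\begin{proof}[Proof of theorem \ref{due}]
If $\delta\le1$, theorem \ref{uno} gives $\beta(P)-\frac12\le\nu(P)\le\beta(P)$. Both numbers are
integers, so they are equal.

Now assume \eqref{N}. Proposition \ref{slice}, with $i=n$, shows that (i) implies (iii).

Assume (iii), and take a closed point $t\in U$. Then $NP(t)=0$ for some $N\ge1$. Every curve
through $t$ has positive height, so none of them lies in the zero locus of $NP$. This gives (ii).

Assume (ii). Then $\beta(P)=n$, and in particular $n\le g$. By theorem \ref{uno} and \eqref{N}, we
have $2\nu(P)>2n-2$. So $\nu(P)=n$, which is (i).
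\end{proof}

\begin{proof}[Proof of corollary \ref{tre}]
We first show that condition (iii) of theorem \ref{due} fails. Choose a non-constant $u\in K$. On
$S$ write $u=u_1/u_0$, where $u_0$ and $u_1$ are polynomials of degree at most $m$. Let $x\in X$ be
a closed point with $u_0(x)\ne0$, and let $\Gamma$ be its closure. Then
$$[K(x):K]\le[k(\Gamma):k(u)]\le m\deg\Gamma .$$
So (iii) would give $\hat h(x)\ge\epsilon/m$ on a dense open subset of $X$, against the hypothesis.

Hence (ii) fails as well. Every closed point of $S$ lies on a torsion leaf, and this leaf has
positive dimension. So through every closed point of $S$ there is a curve on which $P$ is torsion.
It remains to see that enough of these curves dominate $B$.

Consider only models which map to $B$, and let $\Phi$ be the class of a fibre. It is nef. The
argument of section \ref{degrees}, with $D^{d-i}\cdot\Phi$ in place of $D^{n-i}$, shows that the
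numbers
$$a'_i(s)=\ell_s^{\,i}\cdot D^{d-i}\cdot\Phi$$
converge. They are intersection numbers on the generic fibre. Non-degeneracy on $X$ means that
$\lim_s a'_d(s)>0$.

Fix $s$ with $a'_d(s)>2d\,\epsilon_s\,a'_{d-1}(s)$, and a model carrying $\ell_s$. By Siu's
criterion, a positive multiple of $\ell_s-2\epsilon_sD$ has a non-zero section on the generic fibre
of this model. The section extends over a dense open $B_0\subset B$. Let $U\subset S$ be the set of
points over $B_0$ where it does not vanish.

Let $\Gamma$ be a curve which meets $U$ and lies in a fibre over $B$. Its closure lies over a point
of $B_0$, so $(\ell_s-2\epsilon_sD)\cdot\Gamma\ge0$. By \eqref{height}, $\hat h(\Gamma)>0$.
Consequently the torsion curves through the closed points of $U$ all dominate $B$. Their union is
dense in $S$, so their generic points are dense in $X$.
\end{proof}

\section{Two estimates for lengths}\label{lengths}

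The two lemmas used above follow from standard facts on multiplicities. For an $\mm$-primary ideal
$J$, we write $e(J)$ for its Hilbert--Samuel multiplicity.

\begin{lem}\label{low}
Let $(R,\mm)$ be a regular local ring of dimension $c\ge1$, with infinite residue field. Let
$1\le q_1\le\dots\le q_g$ be integers, and let $f_j\in\mm^{q_j}$. Suppose that
$\sigma_1,\dots,\sigma_c\in(f_1,\dots,f_g)$ generate an $\mm$-primary ideal. Then
$$\len R/(\sigma_1,\dots,\sigma_c)\ge q_1\cdots q_c .$$
\end{lem}

\begin{proof}
We use three facts from \cite[\S\S 14 and 17]{Ma}.
\begin{enumerate}
\item[(a)] The multiplicity of an ideal generated by a system of parameters of $R$ equals its colength.
\item[(b)] Any $c$ sufficiently general linear combinations of generators of an $\mm$-primary ideal
generate a reduction of it, and a reduction has the same multiplicity.
\item[(c)] If $y_1,\dots,y_c$ is a system of parameters with $y_i\in\mm^{q_i}$, then the colength of
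$(y_1,\dots,y_c)$ is at least $q_1\cdots q_c$.
\end{enumerate}

The ideal $J=(f_1,\dots,f_g)$ is $\mm$-primary, so $g\ge c$. By (a),
$$\len R/(\sigma_1,\dots,\sigma_c)=e(\sigma_1,\dots,\sigma_c)\ge e(J).$$
Choose a $c\times g$ matrix of coefficients as in (b), general enough that its first $c$ columns
form an invertible matrix. After multiplying by the inverse of that matrix, the reduction is
generated by elements
$$y_i=f_i+\sum_{j>c}u_{ij}f_j,\qquad 1\le i\le c .$$
The sequence $q_j$ is non-decreasing, so $y_i\in\mm^{q_i}$. By (a) and (c),
$e(J)=e(y_1,\dots,y_c)\ge q_1\cdots q_c$.
\end{proof}

\begin{lem}\label{bezout}
Let $H$ be a nef Cartier divisor on a model $S'$, and let $Z\subset S$ be a subvariety of
codimension $c\ge1$. Let $\sigma_1,\dots,\sigma_c$ be global sections of $H$ which form a system of
parameters of $\OO_{S,Z}$. Then
$$\len\OO_{S,Z}/(\sigma_1,\dots,\sigma_c)\le H^c\cdot D^{n-c}.$$
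\end{lem}

\begin{proof}
The ring $\OO_{S,Z}$ is regular, so the $\sigma_i$ form a regular sequence in it. Let $W_i$ be the
part of the cycle of the scheme $\sigma_1=\dots=\sigma_i=0$ which consists of the components
containing $Z$. It is an effective cycle on $S'$ of pure codimension $i$. We have $W_0=[S']$ and
$W_c=\lambda[Z]$, where $\lambda$ is the length in the statement.

For $i<c$, the section $\sigma_{i+1}$ vanishes on no component of $W_i$. By
\cite[Lemma 1.7.2]{Fu}, applied near the generic point of $Z$, its divisor on $W_i$ is the sum of
$W_{i+1}$ and an effective cycle. Since $H$ and $D$ are nef,
$$H^{c-i}\cdot D^{n-c}\cdot W_i\ge H^{c-i-1}\cdot D^{n-c}\cdot W_{i+1}.$$
Therefore $H^c\cdot D^{n-c}\ge\lambda\,D^{n-c}\cdot[Z]\ge\lambda$.
\end{proof}

\section{Appendix: the remaining Newton polygons}

Condition \eqref{N} was used only once, to pass from an isolated zero to non-degeneracy. So a
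positive answer to the rank problem would give theorem \ref{due} and corollary \ref{tre} for all
Newton polygons.

Such an answer cannot come from a better estimate at a single leaf. If $A$ is ordinary, then
$[p^s]=V^sF^s$ with $V^s$ \'etale. So $I_s$ is generated by the $p^s$-th powers of the elements of
$I_0$, and
$$e(I_s)=p^{sc}\,e(I_0).$$
This is exactly the order of growth used in section \ref{concl}, whereas the expected growth of the
degree is $p^{2sc}$. The missing factor corresponds to the \'etale part of $A[p^\infty]$, which the
formal group does not see.

Over $\mathbb{C}$, Gao \cite{Gao} also expresses the Betti rank in terms of abelian subschemes. We
prove no such formula for $\beta(P)$.

\end{document}
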